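\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[theor]{Definition}
\newtheorem{const}[theor]{Construction}
\newtheorem{ex}[theor]{Example}
\newtheorem{re}[theor]{Remark}

\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\MM{{\mathcal M}}
\def\TT{{\mathcal T}}
\def\Sym{{\mathfrak S}}
\def\id{{\rm id}}

\begin{document}

\title[Moduli spaces of smooth hypersurfaces]{The Fermat point and automorphisms of\\ moduli spaces of smooth hypersurfaces}
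\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Royden showed that the moduli orbifold of curves of genus at least three has no nontrivial automorphisms. We prove an analogue for the coarse moduli space of smooth hypersurfaces of degree $d\geq 3$ in $\PP^n$, $n\geq 2$. This affine variety has no nontrivial biholomorphic automorphisms, with exactly two exceptions: plane cubics and cubic surfaces. We also show that these moduli spaces are pairwise non-isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

Let $M_{n,d}$ be the coarse moduli space of smooth complex hypersurfaces of degree $d\geq 3$ in $\PP^n$. It is a normal affine variety. An automorphism of $M_{n,d}$ is an invertible rule that produces a new smooth hypersurface from a given one, both taken up to projective equivalence. We study the following problem: does such a rule exist, other than the identity, if it is only required to be holomorphic?

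For curves of a given genus the answer is classical. Royden~\cite{Ro} proved that all automorphisms of Teichm\"uller space come from mapping classes. Earle and Kra~\cite{EK} extended this to punctured surfaces, which settles the orbifold version of our problem for $n=1$. Automorphisms of the Deligne--Mumford compactifications are found in~\cite{BM,Ma}. Farb~\cite{Fa1} surveys rigidity questions of this kind for other moduli spaces. Baldi, Farb, Javanpeykar and Stover~\cite{BFJS} proved that the moduli orbifold of smooth cubic surfaces has no nontrivial automorphisms. We know of no earlier answer for any of the pairs $(n,d)$ in the next definition.

\begin{de}
A pair $(n,d)$ is \emph{admissible} if $n\geq 2$, $d\geq 3$ and $(n,d)$ is different from $(2,3)$ and $(3,3)$.
\end{de}

We prove that for every admissible pair the identity is the only biholomorphic automorphism of $M_{n,d}$, see Theorem~\ref{main}. For the two remaining pairs the coarse space has infinitely many automorphisms, see Example~\ref{exc}. We also show that $M_{n,d}$ determines $n$ and $d$, see Corollary~\ref{iso}.

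The proof is organized around the Fermat hypersurface. An automorphism must fix the corresponding point and normalize the group $A$ of its diagonal symmetries. By looking at the $A$-weights in the tangent space, we reduce to an automorphism that commutes with $A$, see Proposition~\ref{fermat}. Such an automorphism preserves the loci of hypersurfaces $g+x_i^d=0$, and we may assume by induction on $n$ that it is trivial on them. The orbifold fundamental group is generated by $A$ and one loop $\tau$ around the discriminant, see Proposition~\ref{gen}. The main point is that for $d\geq 5$ the monodromy along $\tau$ is determined up to sign by the monodromy along these loci, see Proposition~\ref{lin}. Hodge theory then finishes the argument. Cubics and quartics are treated separately, by means of pencils with large symmetry groups.

Our generators are an equivariant version of those used by L\"onne~\cite{Lo}, which go back to the vanishing cycles of Pham~\cite{Ph}. The passage from $g$ to $g+x^d$ was applied to discriminant complements by Carlson and Toledo~\cite{CT}. The strategy of identifying a holomorphic map through its monodromy and the rigidity of variations of Hodge structure is also not new, see for instance~\cite{Fa2}.

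\section{Preliminaries}

Unless stated otherwise, the pair $(n,d)$ is admissible.

\subsection{The moduli orbifold}

Let $V=\CC[x_0,\ldots,x_n]_d$ and let $U=U_{n,d}\subset V$ be the set of forms defining smooth hypersurfaces. Its complement is the irreducible discriminant hypersurface. The group $\PGL_{n+1}$ acts on $\PP(U)$ properly and with finite stabilizers~\cite[Chapter~4, \S2]{MFK}. We denote the quotient orbifold by $\MM_{n,d}$. Its underlying space is $M_{n,d}$.

For $f\in U$ let $\Lin(f)\subset\PGL_{n+1}$ be the stabilizer of the hypersurface, and let $R(f)=\CC[x_0,\ldots,x_n]/(\partial_0f,\ldots,\partial_nf)$ be the Jacobian algebra. An orbifold chart at $f$ is a neighbourhood of zero in $R(f)_d$. An element of $\Lin(f)$ acts there through any representing matrix that fixes $f$.

\begin{lem}\label{mirror}
The fixed subspace of a nontrivial element of $\Lin(f)$ in $R(f)_d$ has codimension at least two.
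\end{lem}
\begin{proof}
Let $g$ be a non-scalar diagonal matrix with eigenvalues $\lambda_1,\ldots,\lambda_m$. Let $e(g)$ be the number of ordered pairs $(i,j)$ with $\lambda_i\neq\lambda_j$, and put
$$
c_d(g)=\min_{\omega\in\CC^\times}\#\{\text{monomials of degree $d$ with $g$-weight}\neq\omega\}-e(g).
$$
The partial derivatives of $f$ form a regular sequence, so $\mathfrak{gl}_{n+1}$ embeds in $V$ with cokernel $R(f)_d$. Hence the codimension in question is at least $c_d(g)$ with $m=n+1$.

Let $d=3$. For $m=2$ we have $c_3(g)\geq 0$. For $m\geq 3$ let $k$ be the largest multiplicity of an eigenvalue, and delete one variable $y$ with such an eigenvalue. The resulting matrix $g'$ is non-scalar and $e(g)-e(g')=2(m-k)$. The monomials that we lose are the products of $y$ with quadratic monomials. For any $\omega$ and any $i$ there are at least $m-k$ indices $j$ with $\lambda_i\lambda_j\neq\omega$. So at least $m(m-k)/2$ quadratic monomials have weight different from $\omega$. Equality requires that $\lambda_i^2=\omega$ for all $i$ and $m=2k$. Thus
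$$
c_3(g)-c_3(g')\geq (m-4)(m-k)/2,
$$
and the inequality is strict unless $g$ has two eigenvalues $\pm\lambda$ of equal multiplicity. This gives $c_3\geq 0$ for $m=3$. It gives $c_3\geq 1$ for $m=4$, since $c_3=10-8$ for the eigenvalues $\lambda,\lambda,-\lambda,-\lambda$. Then $c_3\geq 2$ for $m\geq 5$.

Finally, $c_{d+1}(g)\geq c_d(g)+2$ for $m\geq 3$. To see this, count the monomials divisible by $y$, and separately the monomials in two other variables with distinct eigenvalues.
\end{proof}

\subsection{Periods and monodromy}

Let $F=x_0^d+\ldots+x_n^d$ be the Fermat form and let $\Pi$ be the orbifold fundamental group of $\MM_{n,d}$ based at $F$. We denote by $H$ the primitive middle cohomology of $\{F=0\}$ with complex coefficients. The monodromy representation $\rho\colon\Pi\to\GL(H)$ preserves the nondegenerate intersection form $\langle\,,\rangle$. We use the following results.

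\begin{enumerate}
\item[(H1)] The period map is an immersion on every orbifold chart. This is the infinitesimal Torelli theorem of Griffiths~\cite[Section~6.3]{Vo}.
\item[(H2)] A loop around the discriminant at a hypersurface with one node acts by $v\mapsto v\pm\langle v,\delta\rangle\delta$, where $\delta$ is the vanishing cycle. This operator has determinant $(-1)^n$, and the $\Pi$-orbit of $\delta$ spans $H$~\cite[Chapters~2 and~3]{Vo}.
\item[(H3)] If two polarized variations of Hodge structure on the same integral local system over a connected quasi-projective manifold coincide at one point, then they coincide everywhere~\cite[Theorem~7.24]{Sc}.
\end{enumerate}

By (H1) and Lemma~\ref{mirror}, each group $\Lin(f)$ acts faithfully on cohomology. So these groups embed in $\Pi$, and the universal cover $\TT=\TT_{n,d}$ of the orbifold is a manifold. We fix the base point $o\in\TT$ over $F$. Let $N$ be the normalizer of $\Pi$ in the group of biholomorphic automorphisms of $\TT$.

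\begin{lem}\label{lift}
Every biholomorphic map $\varphi\colon M_{n,d}\to M_{n',d'}$, where both pairs are admissible, lifts to a biholomorphic map $\TT_{n,d}\to\TT_{n',d'}$ that conjugates one deck group to the other.
\end{lem}
\begin{proof}
By Lemma~\ref{mirror} and the Chevalley--Shephard--Todd theorem, the smooth locus of $M_{n,d}$ consists of the points with trivial stabilizer. Its preimage in $\TT$ has complement of codimension at least two, so it is the universal cover of the smooth locus. Thus $\varphi$ lifts to this preimage. Near a point of the complement the lift takes values in one bounded orbifold chart, by connectedness. Hence it extends holomorphically. The same applies to its inverse.
\end{proof}

\begin{lem}\label{cartan}
Let $\psi\in N$.
\begin{enumerate}
\item[$(i)$] If $\psi(p)=p$ and $d\psi_p=\id$ for some $p\in\TT$, then $\psi=\id$.
\item[$(ii)$] Suppose that $\psi$ fixes a connected complex submanifold $Z$ pointwise. Then the eigenvalues of $d\psi$ on any invariant holomorphic subbundle of $T\TT|_Z$ are constant.
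\item[$(iii)$] If $\psi(o)=o$ and $\rho(\psi\gamma\psi^{-1})=\pm\rho(\gamma)$ for all $\gamma\in\Pi$, then $\psi=\id$.
\end{enumerate}
\end{lem}
\begin{proof}
The period map $P$ is a horizontal immersion of $\TT$. So $\TT$ has a Hermitian metric whose holomorphic sectional curvature is bounded above by a negative constant~\cite[Theorem~9.1]{GS}, and it is Kobayashi hyperbolic. Cartan's theorem~\cite[Theorem~5.5.1]{Ko} gives $(i)$. It also shows that the eigenvalues of $d\psi$ at a fixed point have modulus one. In $(ii)$ they are locally holomorphic on a dense open subset of $Z$, hence constant.

In $(iii)$ both $P$ and $P\circ\psi$ are $\rho$-equivariant, because $-1$ preserves every Hodge structure. They define two variations on the same local system over $\PP(U)$, and these agree at $F$. By (H3) we have $P\circ\psi=P$. By (H1) the map $\psi$ is the identity near $o$, hence everywhere.
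\end{proof}

We will use the same notation for $n=1$ and $d\geq 5$. In this case $\TT_{1,d}$ is the Teichm\"uller space of a sphere with $d$ punctures. The mapping class group $\Pi$ acts on it faithfully and is its whole automorphism group~\cite{Ro,EK}.

\subsection{Fixed loci}\label{loci}

Let $B$ be a subgroup of $\Lin(F)=\Pi_o$. We denote by $Z_B$ the connected component of the fixed locus $\TT^B$ that contains $o$. Let $C_B$ be the group of elements of $\Pi$ that centralize $B$ and preserve $Z_B$. The quotient orbifold $[Z_B/C_B]$ is a connected component of the moduli stack of smooth hypersurfaces with a projective action of $B$. Therefore it is the component containing $F$ of the quotient of $\PP(U)^B$ by the centralizer of $B$ in $\PGL_{n+1}$. If $\psi\in N$ fixes $o$ and centralizes $B$, then it preserves $Z_B$ and normalizes $C_B$. So it acts on this quotient.

\section{Normalizer of the diagonal group}

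Fix a primitive root of unity $\zeta=e^{\pm2\pi\sqrt{-1}/d}$. The sign will be chosen in Construction~\ref{loop}. Let $u_i\in\PGL_{n+1}$ multiply $x_i$ by $\zeta$ and fix the other coordinates. The elements $u_0,\ldots,u_n$ satisfy $u_0\cdots u_n=1$ and generate a group $A\cong\mu_d^n$.

The Hessian of $F$ is proportional to $(x_0\cdots x_n)^{d-2}$. So $F$ determines the coordinates up to order and scaling, and $G:=\Lin(F)=A\rtimes\Sym_{n+1}$. The tangent space $T_o\TT=R(F)_d$ has a basis formed by the monomials of degree $d$ with all exponents at most $d-2$. These monomials are $A$-semi-invariants of pairwise distinct weights.

\begin{lem}\label{unique}
Let $f\in U$ and let $\iota\colon G\to\Lin(f)$ be an injective homomorphism. Then in suitable coordinates $f=F$ and $\iota(A)=A$.
\end{lem}
\begin{proof}
Commutators of matrices representing elements of $\iota(A)$ give an alternating $\Sym_{n+1}$-invariant pairing $A\times A\to\CC^\times$. It takes the same value $\beta$ on all pairs $(u_i,u_j)$ with $i\neq j$. The relation $u_0\cdots u_n=1$ gives $\beta^n=1$, and taking determinants gives $\beta^{n+1}=1$. So $\beta=1$ and $\iota(A)$ is diagonalizable. Then it is the whole $d$-torsion subgroup of the diagonal torus. A semi-invariant of degree $d$ for this subgroup is either a monomial or a linear combination of the $x_i^d$. Since $f$ is smooth, it is such a combination with all coefficients nonzero.
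\end{proof}

\begin{de}
Let $N_0$ be the group of all $\psi\in N$ that fix $o$ and commute with every element of $A$.
\end{de}

Clearly $A\subseteq N_0$. For $\psi\in N_0$ the operator $d\psi_o$ is diagonal in the monomial basis.

\begin{prop}\label{fermat}
We have $N=\Pi N_0$.
\end{prop}
\begin{proof}
Let $\psi\in N$. The stabilizer of $\psi(o)$ in $\Pi$ is isomorphic to $G$. By Lemma~\ref{unique}, after multiplying $\psi$ by an element of $\Pi$ we have $\psi(o)=o$. Conjugation by $\psi$ is then an automorphism $\theta$ of $G$. The same lemma and the uniqueness of the coordinates show that $\theta(A)=A$.

The element $v=\theta(u_0)$ has exactly $n+1$ conjugates. A subgroup of index $n+1$ in $\Sym_{n+1}$ is either the stabilizer of a point $l$ or a transitive subgroup $\PGL_2(\mathbb F_5)$ of $\Sym_6$. In the second case the perfect transitive group $\PSL_2(\mathbb F_5)$ would fix a diagonal matrix representing $v$, so that $v=1$. In the first case $v=u_l^k$. After multiplying $\psi$ by a permutation we get $\theta(a)=a^k$ for all $a\in A$, where $1\leq k<d$ is prime to $d$.

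It follows that the set of $A$-weights of $R(F)_d$ is stable under multiplication by $k$. Write $[r]\in\{0,\ldots,d-1\}$ for the residue of $r$. The weight of the monomial $x_0x_1^jx_2^{d-1-j}$ gives
$$
k+[kj]+[-k(j+1)]=d,\qquad 1\leq j\leq d-2.
$$
So $[k(j+1)]=[kj]+k$ for these $j$. Hence $k(d-1)<d$ and $k=1$.
\end{proof}

It remains to prove that $N_0=A$. Let $Z_i$ and $C_i$ be the objects of Section~\ref{loci} for the subgroup $\langle u_i\rangle$. The relevant hypersurfaces are given by $g+x_i^d$, where $g$ is a smooth form in the other variables. The centralizer of $u_i$ is $\GL_n$. Thus
\begin{equation}\label{stratum}
[Z_i/C_i]=[U_{n-1,d}/\GL_n].
\end{equation}
The space $T_oZ_i$ is spanned by the basis monomials that do not involve $x_i$.

\begin{lem}\label{restr}
Suppose that $d\geq 5$, or that $d=4$ and $n\geq 3$. Let $\psi\in N_0$.
\begin{enumerate}
\item[$(i)$] If $N_0=A$ for the pair $(n-1,d)$, then $\psi$ acts on each $Z_i$ as an element of $A$.
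\item[$(ii)$] If $\psi$ is the identity on $Z_i$, then it commutes with every element of $C_i$.
\end{enumerate}
\end{lem}
\begin{proof}
A general form in $U_{n-1,d}$ has no projective symmetries. So by~\eqref{stratum} the kernel of the action of $C_i$ on $Z_i$ is $\langle u_i\rangle$, and $Z_i$ is a Galois cover of $\MM_{n-1,d}$ with group $C_i/\langle u_i\rangle$.

$(i)$. Lift $\psi|_{Z_i}$ to the universal cover $\TT_{n-1,d}$ so that it fixes the base point. The lift normalizes the deck group and commutes with $A/\langle u_i\rangle$. So it belongs to $A/\langle u_i\rangle$.

$(ii)$. The map $\gamma\mapsto\psi\gamma\psi^{-1}\gamma^{-1}$ is a homomorphism $h\colon C_i\to\langle u_i\rangle$ that is trivial on $A$. By~\eqref{stratum} the group $C_i$ is a quotient of $\pi_1(U_{n-1,d})$. The abelianization of the latter group is $\ZZ$, via the winding number of the discriminant. Choose $j\neq i$ and let the coefficient of $x_j^d$ in $F$ run once around the unit circle. This loop represents $u_j^{\pm1}$. The discriminant of a diagonal form in $n$ variables is a constant times the $(d-1)^{n-1}$-th power of the product of its coefficients. So the loop has winding number $(d-1)^{n-1}$, which is prime to $d$. Hence $h$ is trivial.
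\end{proof}

\section{Generators of the fundamental group}

\subsection{A loop around the discriminant}

For $s\in\CC^n$ consider the form
$$
F_s=x_0^d+\sum_{j=1}^n\left(x_j^d-d\,s_jx_0^{d-1}x_j\right).
$$
Its singular points satisfy $x_0\neq 0$. In the chart $x_0=1$ they are given by
\begin{equation}\label{sing}
x_j^{d-1}=s_j\ \text{ for }\ 1\leq j\leq n,\qquad x_1^d+\ldots+x_n^d=\frac1{d-1}.
\end{equation}
Let $D_n\subset\CC^n$ be the hypersurface on which~\eqref{sing} has a solution. For $1\leq k\leq n$ let $D_k$ be its intersection with $\CC^k=\{s_{k+1}=\ldots=s_n=0\}$, and let $S_k=\CC^k\setminus D_k$. The group $\langle u_1,\ldots,u_k\rangle=\mu_d^k$ acts on $S_k$ diagonally. Let
$$
\Gamma_k=\pi_1(S_k,0)\rtimes\mu_d^k
$$
be the orbifold fundamental group of the quotient. The family $F_s$ gives a homomorphism $\Gamma_n\to\Pi$ that is the identity on $A$.

\begin{const}\label{loop}
By the triangle inequality, the convex invariant domain
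$$
\Omega_k=\Big\{s\in\CC^k\ \Big|\ \sum_j|s_j|^{d/(d-1)}<\frac1{d-1}\Big\}
$$
lies in $S_k$. Let $\Sigma_k$ be the part of its boundary where all $s_j$ are real and positive. For $s\in\Sigma_k$ the system~\eqref{sing} has exactly one solution, and near $s$ the set $D_k$ is the smooth hypersurface $\sum s_j^{d/(d-1)}=1/(d-1)$. Let $\tau_k\in\Gamma_k$ be the loop that goes inside $\Omega_k$ from $0$ towards a point of $\Sigma_k$, makes a small positive turn around $D_k$ and returns. Since $\Sigma_k$ is connected, $\tau_k$ does not depend on the point.

We denote the image of $\tau_n$ in $\Pi$ by $\tau$. For $s\in\Sigma_n$ the unique singular point is a node, and the family is transversal to the discriminant. So (H2) applies to $\tau$. We choose the sign in $\zeta$ so that a small positive loop around $s_i^d=0$ in $\Omega_k/\mu_d^k$ represents $u_i$.
\end{const}

\begin{lem}\label{root}
Let $k\geq 2$ and $1\leq i\leq k$. There is a loop $\gamma_i$ in $S_k\cap\{s_i=0\}$ such that
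$$
(\tau_ku_i)^{d-1}=\gamma_iu_i^{-1}.
$$
For $i=k$ we may take $\gamma_k=\tau_{k-1}$. In particular, the element $z_i=(\tau u_i)^{d-1}$ of $\Pi$ belongs to $C_i$ for $1\leq i\leq n$.
\end{lem}
\begin{proof}
Take $b\in\partial\Omega_k$ with $b_i=0$ and $b_j>0$ for $j\neq i$. The functions $s_i$ and
$$
y=\frac1{d-1}-\sum_{j\neq i}s_j^{d/(d-1)}
$$
are part of a coordinate system at $b$. Only the branches $x_j=s_j^{1/(d-1)}$, $j\neq i$, that are positive at $b$ contribute to~\eqref{sing} near $b$. So $D_k$ is locally given by $s_i^d=y^{d-1}$.

Pass to the quotient by $u_i$, with coordinate $\sigma=s_i^d$. We get the complement of the curve $\sigma=y^{d-1}$, with an orbifold locus along $\sigma=0$, multiplied by a ball. Its fundamental group is generated by the loops around the two special points of the $\sigma$-line $y=y_0$, where $y_0>0$ is small. These loops represent $\tau_k$ and $u_i$.

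The circle acts on this local model by $(y,\sigma)\mapsto(\lambda y,\lambda^{d-1}\sigma)$, and the class of an orbit is central in the local group. We compute it in two ways. The region $|\sigma|>|y|^{d-1}$ retracts to a $\sigma$-circle enclosing both special points, and there the orbit is $(\tau_ku_i)^{d-1}$. In the region $|\sigma|<|y|^{d-1}$ the orbit is $\gamma_iu_i^{d-1}$, where $\gamma_i$ is the loop around $y=0$ in $\{s_i=0\}$.
\end{proof}

\subsection{Generation}

We need a special case of~\cite[Lemma~1.5(C)]{No}. Let $Y\to Y'$ be a smooth morphism of connected smooth varieties with connected general fibre. Suppose that $Y'$ is simply connected and the image has complement of codimension at least two. Then the fundamental group of a general fibre maps onto $\pi_1(Y)$.

\begin{prop}\label{gen}
The group $\Pi$ is generated by $A$ and $\tau$.
\end{prop}
\begin{proof}
We first show that $\Gamma_n\to\Pi$ is surjective. The group $\pi_1(U)$ maps onto $\Pi$. The discriminant is irreducible and involves the coefficient of $x_0^d$. So the result above applies to $U\to V/\CC x_0^d$. The discriminant has weight $d(d-1)^n$ under scaling of $x_0$, hence degree at most $(d-1)^n$ in that coefficient. Our projection is a fibre bundle over the Zariski open set where it has $(d-1)^n$ distinct roots. So the fundamental group of any fibre over this set maps onto $\pi_1(U)$.

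For general $s$ the line $F_s+tx_0^d$ gives such a fibre. Indeed, its singular members correspond to the $(d-1)^n$ distinct values $1+t=(d-1)\sum x_j^d$ with $x_j^{d-1}=s_j$. Remove also the point $t=-1$. Scaling $x_0$ brings each remaining member into the family $S_n$, uniquely up to $A$. Thus the map from this punctured line to $\MM_{n,d}$ factors through $[S_n/A]$, and surjectivity follows.

Now we prove by induction that $\Gamma_k$ is generated by $\mu_d^k$ and $\tau_k$. This is clear for $k=1$, since $D_1$ is one $\mu_d$-orbit. Let $k\geq 2$. Apply the result of Nori to the projection of the blow-up of $S_k$ at $0$ to $\PP^{k-1}$. We see that $\pi_1(S_k)$ is generated by the loops in a general line $\ell$ through $0$.

Choose $\ell$ close to a general line $\ell_0$ through $0$ in $\CC^{k-1}$. If $v$ is a direction vector of $\ell_0$, then no sum $\sum\xi_j^d$ with $\xi_j^{d-1}=v_j$ vanishes. By~\eqref{sing} the points of $\ell\cap D_k$ stay bounded as $\ell$ tends to $\ell_0$. So they lie near the points of $\ell_0\cap D_{k-1}$. Hence $\pi_1(S_k)$ is generated by the local fundamental groups at general points of $D_{k-1}$, joined to $0$ by paths in $S_{k-1}$.

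The set $D_{k-1}/\mu_d^{k-1}$ is irreducible, since $D_{k-1}$ is the image of an affine Fermat hypersurface. Along a dense Zariski open subset of $D_{k-1}$ containing $\Sigma_{k-1}$, the hypersurface $D_k$ has the local form found in the proof of Lemma~\ref{root}. Therefore all our local groups are conjugate, by elements coming from $\Gamma_{k-1}$, to the one considered there. That group lies in $\langle\tau_k,u_k\rangle$. By induction $\Gamma_{k-1}$ is generated by $\mu_d^{k-1}$ and $\tau_{k-1}=(\tau_ku_k)^{d-1}u_k$. This completes the proof.
\end{proof}

\section{Rigidity of the monodromy}

In this section we write $u_i$, $\tau$ and $z_i$ for their images under $\rho$, and $1\leq i\leq n$. The space $H$ has a basis $e_a$ indexed by the set
$$
X=\{a\in(\ZZ/d)^n\mid a_1,\ldots,a_n\neq 0,\ a_1+\ldots+a_n\neq 0\}
$$
such that $u_ie_a=\zeta^{a_i}e_a$, see~\cite[Theorem~I]{Sh}. The intersection form pairs $e_a$ with $e_{-a}$. By (H2) we have $\tau(v)=v+w(v)\delta$, where $w=\pm\langle\,\cdot\,,\delta\rangle$.

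The span of $A\delta$ is invariant under $A$ and $\tau$. By Proposition~\ref{gen} and (H2) it equals $H$. So all coordinates of $\delta$ are nonzero, and the same is true for $w$. We rescale the basis so that $w(e_a)=1$ for all $a$. For $Y\subseteq X$ let $E(Y)$ be the span of the $e_a$ with $a\in Y$, and let $E_0(Y)=E(Y)\cap\ker w$. Put $X_{i,c}=\{a\in X\mid a_i=c\}$.

Let $L_i$ be the span of the vectors $u_i^k\delta$. It has dimension $d-1$, and its basis consists of the projections of $\delta$ to the spaces $E(X_{i,c})$, $c\neq 0$. We call the pair $(n,d)$ \emph{special} if $n$ and $d$ are both even.

\begin{lem}\label{eigen}
The operator $z_i$ acts on $L_i$ as a scalar $\varepsilon_i=\pm1$. For $c\neq 0$ its generalized eigenspace with eigenvalue $\zeta^{-c}$ is $L_i+E(X_{i,c})$ if the pair is special and $c=d/2$. In all other cases this eigenspace is $E_0(X_{i,c})$.
\end{lem}
\begin{proof}
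By Lemma~\ref{root}, $z_i$ commutes with $u_i$. It also commutes with $\tau u_i$, hence with $\tau$. As it is an isometry, $z_i\delta=\varepsilon_i\delta$ with $\varepsilon_i=\pm1$. This gives the first claim. If $d$ is even, then $\tau u_i$ has determinant $(-1)^{n+1}$ on $L_i$, so $\varepsilon_i=(-1)^{n+1}$. Thus $\zeta^{-c}=\varepsilon_i$ exactly when the pair is special and $c=d/2$. On $H/L_i$ and on each $E_0(X_{i,c})$ the operator $\tau$ is trivial, so $z_i$ acts there as $u_i^{-1}$. The second claim follows by comparing dimensions.
\end{proof}

\begin{prop}\label{lin}
Let $d\geq 5$. Suppose that $T$ is an isometry of $H$ such that $(Tu_i)^{d-1}=z_i$ for $i=1,\ldots,n$. Then $T=\pm\tau$.
\end{prop}
\begin{proof}
The operator $z_i$ commutes with $Tu_i$ and with $u_i$, hence with $T$. So $T$ preserves the eigenspaces of Lemma~\ref{eigen}.

A \emph{line} of direction $i$ is a nonempty subset of $X$ obtained by fixing all coordinates except the $i$-th. It has at least $d-2$ points. In the special case we call a line an \emph{axis} if all its fixed coordinates equal $d/2$. The point $(d/2,\ldots,d/2)$ is then not in $X$. So the points of the axes are those with exactly one coordinate different from $d/2$, and any other line contains at most one of them. In the non-special case there are no axes. Let $X'$ be the complement of the axes in $X$. Every line that is not an axis has at least three points in $X'$.

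\emph{Step 1. If a line $\ell$ is not an axis, then $T$ preserves $E_0(\ell)$.}
We claim that $E_0(\ell)$ is the intersection of the generalized eigenspaces corresponding to the fixed coordinates of $\ell$. This is clear unless one of them has the form $L_k+E(X_{k,d/2})$. In that case another one has the form $E_0(X_{j,c})$. Let $v$ belong to both, and let $c'\neq d/2$. The projection of $v$ to $E(X_{k,c'})$ is proportional to that of $\delta$ and is supported in $X_{j,c}$. Since $X_{k,c'}\not\subseteq X_{j,c}$, it is zero. So $v\in E(X_{k,d/2})$, and the claim follows.

\emph{Step 2. The operator $T$ is a scalar on $E_0(X')$.}
Let $p\neq p'$ be points of $X'$ on a line $\ell$ of direction $i$, and let $j\neq i$. Replace the $j$-th coordinate of $p$ and $p'$ by a residue $c$, and call the results $q$ and $q'$. We can choose $c\neq p_j$ so that $q,q'\in X'$. Indeed, it suffices to avoid $0$, $p_j$, two values that make a sum of coordinates zero, and in the special case $d/2$. In that case $d\geq 6$.

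Let $\ell'$, $m$, $m'$ be the lines through $\{q,q'\}$, $\{p,q\}$, $\{p',q'\}$. By Step~1 the space
$$
\big(E_0(\ell)\oplus E_0(\ell')\big)\cap\big(E_0(m)\oplus E_0(m')\big)=\CC\,(e_p-e_{p'}-e_q+e_{q'})
$$
is $T$-invariant, and so is each of the four summands. Hence $e_p-e_{p'}$ and $e_p-e_q$ are eigenvectors with the same eigenvalue. As all differences $e_p-e_{p'}$ on $\ell\cap X'$ are eigenvectors, $T$ is a scalar on $E_0(\ell\cap X')$. Moreover, two lines that meet in a point of $X'$ have the same scalar.

It remains to join any two points of $X'$ by changing one coordinate at a time. Let $Q$ be the set of nonzero residues, with $d/2$ removed in the special case. Then $|Q|\geq 4$, and every point of $X'$ can be joined to $Q^n\cap X$. Suppose that $p,r\in Q^n\cap X$ differ in two coordinates $i$ and $j$. Change $p_j$ to some $c\in Q$, and then change $p_i$ to $r_i$. At most two values of $c$ are forbidden. This reduces the number of coordinates in which the points differ, and we conclude by induction.

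\emph{Step 3. The operator $T$ is a scalar $t=\pm1$ on $\ker w$.}
Let $t$ be the scalar from Step~2. The space $E_0(X')$ is a hyperplane in the nondegenerate space $E(X')$ of dimension at least three. So it is not isotropic, and $t^2=1$. Since $T$ is an isometry,
$$
(T-t)H\subseteq E_0(X')^\perp=\CC\delta+E(X\setminus X').
$$
Every point $p$ of an axis lies on a line $\ell$ whose other points belong to $X'$. The space $E_0(\ell)$ meets the right-hand side trivially, because all coordinates of $\delta$ are nonzero. By Step~1 we get $T=t$ on $E_0(\ell)$. These spaces together with $E_0(X')$ span $\ker w$.

\emph{Step 4.}
Now $(T-t)H\subseteq(\ker w)^\perp=\CC\delta$. So $T=tT_\eta$ for some $\eta\in\CC$, where $T_\eta(v)=v+\eta w(v)\delta$. Restricting the equality $(Tu_1)^{d-1}=z_1$ to $E_0(X_{1,1})$, we find $t^{d-1}=1$. Hence $(T_\eta u_1)^{d-1}=\varepsilon_1$ on $L_1$. The vector $\delta$ is cyclic for $T_\eta u_1$ in $L_1$, so the characteristic polynomial of this operator on $L_1$ is $\lambda^{d-1}-\varepsilon_1$. The same holds for $T_1u_1=\tau u_1$.

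On the other hand, this polynomial is an affine function of $\eta$, since we perturb $u_1$ by an operator of rank one. It is not constant, because for $\eta=0$ it equals $1+\lambda+\ldots+\lambda^{d-1}$. Therefore $\eta=1$.
\end{proof}

\section{Automorphisms of moduli spaces of hypersurfaces}

\subsection{Degree at least five}

\begin{prop}\label{five}
If $d\geq 5$ and $n\geq 1$, then $N_0=A$.
\end{prop}
\begin{proof}
For $n=1$ we have $N=\Pi$ by~\cite{Ro,EK}. So $N_0$ is the centralizer of $A$ in the dihedral group $\Lin(F)$, which is $A$.

Let $n\geq 2$ and $\psi\in N_0$. By induction and Lemma~\ref{restr}$(i)$, $\psi$ acts on each $Z_i$ as an element of $A$. For $1\leq j\leq n$ the basis monomials $x_0^{d-2}x_j^2$ and $x_0^{d-3}x_j^3$ are tangent to $Z_i$ whenever $i\neq 0,j$. So $d\psi_o$ multiplies them by $\xi_j^2$ and $\xi_j^3$ for some $\xi_j\in\mu_d$. After multiplying $\psi$ by an element of $A$, we may assume that all $\xi_j=1$. For $i\geq 1$, an element of $A$ that fixes these monomials for all $j\neq i$ is a power of $u_i$. Hence $\psi$ is the identity on $Z_1,\ldots,Z_n$.

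By Lemmas~\ref{restr}$(ii)$ and~\ref{root}, $\psi$ commutes with $z_i=(\tau u_i)^{d-1}$. So the isometry $T=\rho(\psi\tau\psi^{-1})$ satisfies the assumptions of Proposition~\ref{lin}, and $T=\pm\rho(\tau)$. By Proposition~\ref{gen} we get $\rho(\psi\gamma\psi^{-1})=\pm\rho(\gamma)$ for all $\gamma\in\Pi$. Lemma~\ref{cartan}$(iii)$ gives $\psi=\id$.
\end{proof}

\subsection{Cubics and quartics}

\begin{lem}\label{cocycle}
Let $d=3$ and $n\geq 4$, or let $(n,d)=(2,4)$. Then every $\psi\in N_0$ can be multiplied by an element of $A$ so that it centralizes $G$.
\end{lem}
\begin{proof}
The group $A$ is its own centralizer in $G$. So $g\mapsto\psi g\psi^{-1}g^{-1}$ is a cocycle of $\Sym_{n+1}$ with values in $A$, and it suffices to show that $H^1(\Sym_{n+1},A)=0$. For $d=3$, Shapiro's lemma applied to $A=\mu_3^{n+1}/\mu_3$ gives an exact sequence
$$
H^1(\Sym_n,\mu_3)\to H^1(\Sym_{n+1},A)\to H^2(\Sym_{n+1},\mu_3).
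$$
The outer terms vanish, since the abelianization and the Schur multiplier of a symmetric group are $2$-groups. For $(n,d)=(2,4)$ the $2$-group $A$ is an induced module over the Sylow $2$-subgroup of $\Sym_3$ that exchanges $u_1$ and $u_2$. So the cohomology vanishes again.
\end{proof}

\begin{prop}\label{three}
If $d=3$ and $n\geq 4$, then $N_0=A$.
\end{prop}
\begin{proof}
Let $\psi\in N_0$ centralize $G$. The $G$-module $R(F)_3$ has the basis $x_ix_jx_k$, $i<j<k$, and is irreducible. So $d\psi_o$ is a scalar. By Lemma~\ref{cartan}$(i)$ it suffices to find a curve through $o$ that is fixed pointwise.

Put $m=n+1$ and $B=\Sym_m$. Let $y=\frac1m\sum x_i$ and $q_k=\sum(x_i-y)^k$. A smooth symmetric cubic is proportional to $ay^3+byq_2+q_3$ with $(a,b)\neq(0,0)$. The centralizer of $B$ in $\PGL_m$ acts by scaling $y$. So $Z_B/C_B$ is an open subset of the projective line with coordinate $a/b^3$, and the stabilizers are trivial for $b\neq 0$. The cubic
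$$
\sum x_i^3-\frac1v\Big(\sum x_i\Big)^3=\Big(m-\frac{m^3}v\Big)y^3+3yq_2+q_3
$$
shows that $v$ is also a coordinate on this line. The value $v=\infty$ corresponds to $F$, and $v=0$ corresponds to $y^3+q_3$. At a singular point all $x_i^2$ are equal. Taking $x_i=\pm1$, we see that the cubic is singular exactly for
$$
v=(m-2k)^2,\qquad 0\leq k\leq m/2.
$$
The automorphism of $Z_B/C_B$ induced by $\psi$ is thus an affine map of the $v$-line that permutes these numbers. There are at least three of them, and the gaps between consecutive ones strictly increase. So the map is the identity, and $\psi$ fixes $Z_B$ pointwise near $o$.
\end{proof}

We recall some facts about the Klein quartic $\kappa$, see~\cite[Section~1]{El} and~\cite[Section~6.5]{Do}. It is the only smooth plane quartic with $168$ automorphisms. The group $K=\Lin(\kappa)\cong\PSL_2(\mathbb F_7)$ lifts to a subgroup of $\GL_3$ fixing $\kappa$. The $K$-modules $R(\kappa)_2$, $R(\kappa)_3$, $R(\kappa)_4$ are irreducible of dimensions $6$, $7$, $6$. The group $K$ has two conjugacy classes of subgroups isomorphic to $\Sym_4$. These subgroups are maximal, and the two classes are exchanged by every non-inner automorphism. In the pencil
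$$
f_t=x_0^4+x_1^4+x_2^4+t\,(x_0^2x_1^2+x_0^2x_2^2+x_1^2x_2^2)
$$
the Klein quartic appears exactly at $t=\frac32(-1\pm\sqrt{-7})$.

\begin{prop}\label{four}
If $d=4$ and $n\geq 2$, then $N_0=A$.
\end{prop}
\begin{proof}
Let $\psi\in N_0$. We argue by induction on $n$.

Let $n=2$. We may assume that $\psi$ centralizes $G$. Let $B\cong\Sym_4$ be generated by the permutations and sign changes of the coordinates. Its centralizer in $\PGL_3$ is trivial, so $[Z_B/C_B]$ is the curve of smooth members of the pencil $f_t$. The singular members are $t=-2,-1,2,\infty$. Thus $\psi$ induces a M\"obius transformation that fixes $0$ and permutes these four points. It preserves the real circle, so it is either the identity or the involution $t+2\mapsto 4/(t+2)$. It must also preserve the pair of Klein points, where $|t+2|=4$. Hence it is the identity, and $\psi$ fixes $Z_B$ pointwise.

Take $p\in Z_B$ over a Klein point. Conjugation by $\psi$ is an automorphism of $\Pi_p\cong K$ that is trivial on $B$. So it is inner, and then trivial. By Schur's lemma $d\psi_p$ is a scalar. This scalar equals $1$, as $Z_B$ is a fixed curve. Thus $\psi=\id$.

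Let $n\geq 3$. By Lemma~\ref{restr}$(i)$, $\psi$ acts on each $Z_i$ as some $a_i\in A$. We may assume that $a_n=1$. By Lemma~\ref{cartan}$(i)$ it suffices to show that $d\psi_o$ is the differential of a power of $u_n$.

Suppose that $n=3$. The normal bundle of $Z_3$ is the sum of two eigenbundles of $u_3$. Their fibres over $g+x_3^4$ are $x_3R(g)_3$ and $x_3^2R(g)_2$. By Lemma~\ref{restr}$(ii)$, $\psi$ centralizes $C_3$. So at a point with $g=\kappa$ it acts on these fibres by scalars $c_1$ and $c_2$. By Lemma~\ref{cartan}$(ii)$, the diagonal operator $d\psi_o$ multiplies every basis monomial of degree $k=1,2$ in $x_3$ by $c_k$. Compare this with the action of $a_2$ on $x_0^2x_1x_3$, $x_0x_1^2x_3$ and $x_0^2x_3^2$. We get $c_1\in\mu_4$ and $c_2=c_1^2$, as required.

Suppose that $n\geq 4$. For $i<n$ the element $a_i$ fixes all monomials $x_j^2x_kx_l$ with distinct indices outside $\{i,n\}$. So it acts on $Z_i$ as a power of $u_n$. For any $i,j<n$ there is a monomial $x_k^2x_lx_n$ tangent to both $Z_i$ and $Z_j$. So this power does not depend on $i$. Finally, every monomial of degree four omits some variable, so the spaces $T_oZ_i$ span $T_o\TT$.
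\end{proof}

\subsection{The main theorem}

\begin{theor}\label{main}
Let $n\geq 2$, $d\geq 3$ and $(n,d)\neq(2,3),(3,3)$. Then every biholomorphic automorphism of $M_{n,d}$ is the identity. In particular, the affine variety $M_{n,d}$ has no nontrivial regular automorphisms.
\end{theor}
\begin{proof}
By Lemma~\ref{lift} an automorphism lifts to an element of $N$. By Proposition~\ref{fermat} we have $N=\Pi N_0$. By Propositions~\ref{five}, \ref{three} and~\ref{four} we have $N_0=A\subset\Pi$. So $N=\Pi$, and this group acts trivially on $M_{n,d}$.
\end{proof}

\begin{ex}\label{exc}
Both exceptions are necessary. The space $M_{2,3}$ is the affine $j$-line. The space $M_{3,3}$ is the quotient of $\CC^4$ by a diagonal action of $\mu_4$, see~\cite[Section~9.4.5]{Do}, so it is a toric variety. This agrees with~\cite{BFJS}. Cubic surfaces with an Eckardt point form a divisor with nontrivial stabilizers, and automorphisms of the coarse space need not lift to the orbifold.
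\hfill$\diamond$
\end{ex}

The stabilizer of the Fermat point also distinguishes the moduli spaces from each other.

\begin{cor}\label{iso}
Let $(n,d)$ and $(n',d')$ be admissible. If $\varphi\colon M_{n,d}\to M_{n',d'}$ is biholomorphic, then $(n,d)=(n',d')$ and $\varphi=\id$.
\end{cor}
\begin{proof}
By Lemma~\ref{lift} the group $G=\mu_d^n\rtimes\Sym_{n+1}$ embeds in $\PGL_{n'+1}$. Define $\beta$ as in the proof of Lemma~\ref{unique}. Exchanging $u_0$ and $u_1$ shows that $\beta^2=1$. So the squares of the elements of $A$ form a diagonalizable subgroup. It has rank $n$ because $d\geq 3$. Hence $n\leq n'$, and $n=n'$ by symmetry. The dimension $\binom{n+d}{n}-(n+1)^2$ then determines $d$. It remains to apply Theorem~\ref{main}.
\end{proof}

\begin{re}
Invertibility enters the proof through the action on stabilizers, which makes the Fermat point fixed. We do not know whether every non-constant holomorphic map from the orbifold $\MM_{n,d}$ to itself is the identity.
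\end{re}

\end{document}
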